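# ZOIQ is decidable: regular paths with nominals, inverses and counting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that satisfiability and finite satisfiability for the description logic ZOIQ are decidable in exponential space. The result holds for two-variable logic with counting extended by regular reachability. Finitely satisfiable sentences have models of doubly exponential size, which is optimal. It follows that containment of recursive SHACL shapes is decidable in the joint presence of constants, inverse properties, counting on single steps and arbitrary property paths.

## 1. Introduction

Leinberger et al. [1] showed that containment of SHACL shapes is subsumption over finite models in a description logic. They left out alternative paths and the Kleene star. With these restored, SHACL has four features at once: constants (nominals), inverses, counting and regular paths.

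The description logic combining these features is ZOIQ [2]. Its core is propositional dynamic logic with converse, nominals and graded modalities. To our knowledge, its decidability has been open both over arbitrary models and over finite models.

**Best previous results.**

- Dropping one of nominals, inverses or counting makes satisfiability ExpTime-complete [2]. Dropping regular paths gives a fragment of C², two-variable logic with counting, for which both problems are NExpTime-complete [3]. Replacing regular paths by general fixed points gives undecidability [4].
- With all four features, decidability was known under restrictions on the starred expressions (Jung, Lutz and Zeume [5]) or on the reachability assertions [6].
- Finite satisfiability of C² is decidable with two distinguished forests, and satisfiability with one [7].
- Jeż, Michaliszyn and Witkowski [8] recently proved that finite satisfiability of two-variable logic *without counting* is decidable with any number of successor relations. They obtain 2ExpSpace and triply exponential models. The infinite case in [9] allows arbitrary order types, so it does not impose reachability.
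- The decidable SHACL fragments of [10] have general paths or counting, but not both.

**New results.** We use unary and binary predicates and equality. Counting quantifiers are written in binary. The logic C²_reg extends C² by formulas ⟨𝒜⟩(x), where 𝒜 is a finite automaton whose transitions are labelled by formulas ψ(x,y) of C²_reg. The formula holds at a₀ if there are elements a₁,…,aₙ and an accepted word ψ₁…ψₙ with ψᵢ(aᵢ₋₁,aᵢ) for all i. These formulas may be negated and nested.

**Theorem 1.** *Satisfiability and finite satisfiability for C²_reg are in ExpSpace. A finitely satisfiable sentence of length n has a model with at most $2^{2^{\mathrm{poly}(n)}}$ elements.*

**Corollary 2.** *The following problems are in ExpSpace.*

1. *Satisfiability and finite satisfiability of ZOIQ knowledge bases.*
2. *Shape containment in the sense of [1] for recursive SHACL with constants, arbitrary property paths under ∃ and ∀, and counting over properties and their inverses.*
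3. *Satisfiability and finite satisfiability of C² with any number of rooted forests, or of successor relations of orders that are finite or of type ω.*

The finite case of item 3 extends [8] to counting and lowers both of its bounds by one exponential. Doubly exponential models are necessary, since C² can describe a binary tree of depth 2ⁿ. We do not determine the exact complexity: the lower bound for Theorem 1 remains NExpTime.

**Method.** We reduce the logic to a problem about gluing tiles so that certain deterministic walks halt. In the finite case we cancel cycles by signed counting, as in [8]. We then express the counting series as a period integral and bound its order of vanishing geometrically. In the infinite case we straighten the walks and classify the ways in which they can be trapped. This reduces the infinite case to the finite one.

## 2. Tile systems

A *tile system* T of *width* k ≥ 1 has a finite set of *colours* with a fixed-point-free involution $c\mapsto\bar c$, called duality. It also has a finite set of *tiles*, some of which are *roots*.

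A tile has a bounded number of coloured *ports*. We use at most three in Section 3 and add one in Section 6. Each port p has an *input* (p,i) and an *output* (p,i) for each *lane* i ∈ [k] = {1,…,k}. The tile carries a partial map δ from its inputs to its outputs.

An *assembly* is a finite or countable set of copies of tiles, together with a partial matching of ports of dual colours. Matched pairs are *edges*, and unmatched ports are *open*. An assembly is *closed* if it has no open port. If q is matched with q′, the output (q,j) *feeds* the input (q′,j).

A *walk* alternately applies δ and passes from an output to the input it feeds. It *halts* when δ is undefined. It *leaves* the assembly when it reaches an output of an open port. A *cycle* is the orbit of a periodic walk. A *solution* is a closed assembly with exactly one root copy in which every walk halts.

Let ‖T‖ be the number of tiles and colours, multiplied by $(k+1)^k$.

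**Theorem 3.** *Both the existence of a finite solution and the existence of a solution are decidable in space polynomial in ‖T‖. If there is a finite solution, there is one with at most $2^{\mathrm{poly}\|T\|}$ tiles.*

## 3. Theorem 3 implies Theorem 1

### Normal form

Number the states of all automata in the sentence by 1,…,k, adding a dummy state if necessary. Introduce unary predicates Uᵢ and binary predicates Eᵢⱼ. Working from the inside out, replace each ⟨𝒜⟩(x) by Uᵢ(x), where i is the initial state of 𝒜. Add the following C² axioms.

- Uᵢ holds everywhere if i is accepting.
- For each transition (i,ψ,j), ψ(x,y) ∧ Uⱼ(y) implies Uᵢ(x).
- Eᵢⱼ(x,y) implies Uⱼ(y), and implies ψ(x,y) for some transition (i,ψ,j).
- For each x and i, at most one pair (y,j) satisfies Eᵢⱼ(x,y). There is one if Uᵢ(x) holds and i is not accepting.

The Eᵢⱼ define a partial map (a,i) ↦ (b,j). Call a model *terminating* if every orbit of this map stops. In a terminating model, Uᵢ holds exactly where an accepting run from i starts. Conversely, every model of the original sentence expands to a terminating model, by choosing E along shortest runs. We may assume that models are countable, because elementary substructures of terminating models are terminating.

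The standard normal form for C² [3] gives, in polynomial time, a sentence

$$\forall x\,\alpha\ \wedge\ \forall x\forall y\,(x=y\vee\beta)\ \wedge\ \bigwedge_h\forall x\,\exists^{=C_h}y\,(f_h(x,y)\wedge x\ne y),$$

where α and β are quantifier-free and the $f_h$ are predicates. On domains larger than $\max C_h$, the reducts of its models are exactly the models of the given sentence. Smaller domains are checked directly in exponential space. We take β to be symmetric.

A *1-type* or *2-type* is a complete atomic description of one element or of two distinct elements. For a ≠ b, say that a *sends to* b if some $f_h(a,b)$ or Eᵢⱼ(a,b) holds. Each element sends to at most $C=k+\sum C_h$ others. Two distinct elements are *adjacent* if one sends to the other, and *silent* otherwise.

### Bounding degrees

**Lemma 4.** *A terminating model can be changed into one on the same domain with a nonempty set K of "hubs" such that:*

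1. *each non-hub is adjacent to at most D non-hubs;*
2. *any two 1-types of non-hubs, possibly equal, extend to a silent 2-type satisfying β.*

*Here |K| and D are at most exponential in the length of the sentence.*

*Proof.* Let K₀ contain C+1 elements of each 1-type, or all of them if there are fewer. Let K consist of K₀ and all elements to which K₀ sends. If a, b ∉ K, then some b′ ∈ K₀ with the 1-type of b is silent with a. This proves (2).

Call an ordered pair *protected* if an orbit starting in K₀ × [k] moves along it. Each such orbit enters a given element at most k times. So at most k²|K₀| protected pairs end in any element.

For each a ∉ K, consider in turn the b ∉ K such that a sends to b, b does not send to a, and (a,b) is unprotected. Choose b′ as above and exchange the 2-types of (a,b) and (a,b′). Such a b′ remains available after earlier exchanges, and different elements a modify different pairs.

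The normal form still holds. Orbits starting in K₀ × [k] are unchanged, and every other orbit is unchanged until it enters K₀. Hence the new model is terminating. It satisfies (1) with D = C + k²|K₀|. ∎

### Encoding

Give the non-hubs numbers from [D²+1], so that two of them differ whenever they are adjacent or have a common adjacent non-hub. The *kind* of an element is its 1-type, together with its name if it is a hub and its number otherwise. Two distinct elements are *linked* if they are adjacent or one of them is a hub.

Represent each element a by a *list*: a head, followed by one cell for each b linked to a. The cell records the kinds of a and b and the 2-type of (a,b). The list starts with a *bounded part*, arranged as follows.

- First comes one cell for each hub other than a, in a fixed order.
- If a is not a hub, cells for non-hubs follow. Their numbers strictly increase and differ from the number of a.
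- If a is a hub, at most C cells for non-hubs follow.

The list of a hub may continue with a finite or infinite *tail* of cells for non-hubs to which it does not send. All recorded types must satisfy α and β. Exactly $C_h$ cells of the bounded part must record $f_h(a,b)$. An automaton with exponentially many states checks these conditions. It stores the kind of a, the position in the bounded part, the last number read and the counters.

Heads and cells become tiles. Consecutive tiles of a list are joined by ports whose colours carry the automaton state. Each cell also has a side port coloured by its record, whose dual is the reversed record. The heads of the hubs are joined in a row by ports of fresh colours, and the first is the root. A closed assembly with one root therefore has exactly one head for each hub.

The transition maps are as follows.

- A walk entering a cell from the side or from below moves up in the same lane.
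- At the head, a walk in lane i follows the loops Eᵢⱼ(a,a) of the 1-type for as long as possible. It then moves down in the resulting lane. We discard 1-types in which these loops can continue forever.
- A walk moving down in lane i leaves through the first side port whose record contains some Eᵢⱼ(a,b), in the least such lane j. It halts if it reaches the tail or the end of the list.
- On the row of hub heads, walks halt.

The tile system depends only on the 1-types of the hubs and on the set of 1-types allowed for non-hubs. We enumerate all choices satisfying Lemma 4(2). Each system has exponential ‖T‖.

A model as in Lemma 4 gives a solution, since every walk halts or reaches a head, and from a head it simulates an orbit.

Conversely, take a solution. Every cell lies below a head, since otherwise a walk would move up forever. Take the lists as elements and read 2-types from the side edges. The conditions on kinds exclude loops and repeated pairs. Give all remaining pairs silent 2-types. The result satisfies the normal form, and it is terminating because the walks halt.

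Both translations preserve finiteness, and the model has no more elements than the solution has tiles. So Theorem 3 implies Theorem 1.

## 4. The order of vanishing of a period

**Theorem 5.** *Let m, d ≥ 2 and let 𝕊 ⊂ ℝᵐ be the unit sphere. Let P ∈ ℂ[x] and H ∈ ℂ[t,w,x] have degree at most d, where x = (x₁,…,xₘ). If*

$$F(t)=\int_{\mathbb S}H\Bigl(t,\frac1{1-tP(x)},x\Bigr)\,d\sigma(x)$$

*is not identically zero near 0, then it vanishes at 0 to order at most $d^{O(m)}$. Here σ is the invariant probability measure on 𝕊.*

The bound does not depend on the coefficients of P and H. The final Wronskian argument is the classical Fuchs relation, which Mardešić [11] used for Abelian integrals in the plane.

*Proof.* Put

$$Y=\{(t,w,x)\in\mathbb C^{m+2}:\ \textstyle\sum x_i^2=1,\ \ w(1-tP(x))=1\}.$$

This is a smooth irreducible variety, and the two equations generate its ideal. Its fibre $Y_t\subset\mathbb C^{m+1}$ is isomorphic to an open subset of the quadric ∑xᵢ² = 1. The form

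$$\omega=H\sum_i(-1)^{i-1}x_i\,dx_1\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_m$$

is holomorphic of top degree on each fibre, hence closed there.

We use three known theorems.

- **Fibration** (Jelonek–Kurdyka [12]). Let a smooth affine variety of codimension two in ℂⁿ have an ideal generated in degree at most e ≥ 2. A nonconstant linear function on it is a locally trivial fibration outside at most $e^{O(n)}$ values. So t : Y → ℂ is a fibration outside a set Σ with $|\Sigma|\le d^{O(m)}$. We add 0 to Σ.
- **Betti numbers** (Milnor [13]). A real algebraic subset of ℝⁿ defined in degree at most e has total Betti number at most $e(2e-1)^{n-1}$. So $\dim H_{m-1}(Y_t;\mathbb C)\le d^{O(m)}$.
- **Regularity** (see Deligne [14, II.7]). A *period* is a function $\int_{\Gamma(t)}\omega$, where Γ(t) is a locally constant homology class of the fibres. Periods are multivalued holomorphic functions on ℂ∖Σ. Near any a ∈ ℂ ∪ {∞}, with local coordinate u = t−a or u = 1/t, each period is a finite sum of terms $u^\alpha(\log u)^j\varphi(u)$ with φ meromorphic at 0.

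Near 0, the function F is a period, because 𝕊 embeds in $Y_t$ for all small t.

**Step 1: growth.** We claim that, at every a, all exponents in the expansion of every period have real part at least −ℓ, for some $\ell=d^{O(m)}$.

Let t(s) be the point with u = s, for small real s > 0. Let Z be the set of pairs (s,v) such that v is a critical value of |y|² on $Y_{t(s)}$. By Lagrange multipliers, Z is the projection of a set defined in degree O(d) in O(m) real variables. Quantifier elimination [15, Ch. 14] describes Z by sign conditions on polynomials of degree at most $e=d^{O(m)}$.

For each s there are finitely many critical values, by the semialgebraic Sard theorem. So Z has empty interior, and it lies in the zero sets of finitely many nonzero polynomials of degree at most e. By Cauchy's root bound, $v=O(s^{-e})$ on Z as s → 0.

Let $K_s$ be the intersection of $Y_{t(s)}$ with the closed ball of radius $s^{-e}$. For small s, all critical points of the proper function |y|² lie in the interior of this ball. Hence $K_s$ is a deformation retract of $Y_{t(s)}$.

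By Hardt's theorem [15, Ch. 9], the family $K_s$ is semialgebraically trivial over some interval (0,ε). Triangulate one fibre semialgebraically. Every locally constant class is then represented by a semialgebraic family of cycles in $K_s$, and integration over these cycles computes the period [16].

In a semialgebraic family of sets of dimension at most m−1, the (m−1)-volume inside a ball of radius ρ is $O(\rho^{m-1})$ [17, Ch. 5]. On our ball, the coefficients of ω are $O(s^{-d-e(d+1)})$. So every period is $O(s^{-\ell})$ along the ray, with ℓ = d + e(d+m).

In the expansion of a nonzero period, take the terms whose exponents have the least real part b. Among these, take the terms with the highest power j of the logarithm. Their sum is $s^b(\log s)^j$ times a nonzero finite sum of imaginary exponentials in log s. This last factor does not tend to zero. Hence b ≥ −ℓ, which proves the claim.

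**Step 2: the Wronskian.** The germs of periods at a point near 0 form a space of dimension $r\le d^{O(m)}$. Choose a basis containing F, and let W ≠ 0 be its Wronskian.

Continuation along a loop multiplies W by a constant. Hence, near each a ∈ ℂ ∪ {∞}, we have $W=u^{\alpha_a}g$ with g holomorphic and g(0) ≠ 0. The form dW/W is therefore rational, and the residue theorem gives $\sum_a\alpha_a=0$.

Outside Σ ∪ {∞} we have $\alpha_a\ge0$. On Σ ∪ {∞}, Step 1 gives $\operatorname{Re}\alpha_a\ge-r\ell-r^2$. If F vanishes to order ν, then $\operatorname{Re}\alpha_0\ge\nu-r\ell-r^2$. Therefore

$$\nu\le(|\Sigma|+1)(r\ell+r^2)=d^{O(m)}.\qquad∎$$

## 5. Finite solutions

### Signed counting

A *marked tile* is a tile together with a set of inputs on which δ is defined and injective. These inputs and their images are *marked*. The *marked colour* of a port consists of its colour, its marked input lanes and its marked output lanes. Duality dualises the colour and exchanges the two sets. A marked colour is *odd* if the sizes of the two sets have odd sum.

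A finite closed assembly of marked tiles is the same thing as a finite closed assembly with a chosen set of cycles. Weight it by $(-1)^{\mathrm{cyc}}$, where cyc is the number of chosen cycles. Summing over all markings of a given assembly yields 1 if it has no cycle, and 0 otherwise.

Let M be the number of dual pairs of marked colours. We may assume M ≥ 1, and M is polynomial in ‖T‖. Call one colour of each pair *positive*. Take a commuting variable $z_c$ for every marked colour, and an exterior variable $\xi_c$ for every odd one.

Let λ be the linear functional on the exterior algebra that sends each product $\prod_{c\in J}\xi_c\xi_{\bar c}$ to 1, where J is a set of positive odd colours. It sends monomials with an unpaired variable to 0. Define a linear functional L by

$$L(z^a\xi)=\lambda(\xi)\prod_{c\text{ positive}}a_c!\quad\text{if }a_c=a_{\bar c}\text{ for all }c,$$

and $L(z^a\xi)=0$ otherwise.

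**Lemma 6.** *Order the ports of each tile, and write c(p) for the marked colour of p. There are signs $\varepsilon_\tau$ such that the monomials*

$$g_\tau=\varepsilon_\tau\prod_{p}z_{c(p)}\prod_{p\text{ odd}}\xi_{c(p)}$$

*have the following property. For all marked tiles $\tau_0,\dots,\tau_N$, the total weight of the closed assemblies on these tiles is $L(g_{\tau_0}\cdots g_{\tau_N})$.*

*Proof.* Take anticommuting symbols $a_s$ for the marked inputs and $b_o$ for the marked outputs. In a closed assembly,

$$\prod_s a_s b_{\delta(s)}=(-1)^{\mathrm{cyc}}\prod_{o\text{ feeds }s}b_o a_s .$$

To see this, write each cycle as one block on the left and move its first symbol to the end of the block.

Let $w_p$ be the product of the symbols at port p, inputs first and in the order of lanes. For nonpositive colours, adjust its sign so that each edge {p,q} with p positive contributes exactly $w_pw_q$ to the product on the right. This adjustment depends only on the colour. A tile τ contributes $\varepsilon_\tau\prod_p w_p$ on the left, with a sign $\varepsilon_\tau$ depending only on τ.

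So $(-1)^{\mathrm{cyc}}$ equals $\prod_i\varepsilon_{\tau_i}$ times the sign of the permutation taking the odd ports from tile order to edge order.

If some dual colours occur unequally often, both sides of the claim are 0. If an odd colour occurs twice, exchanging the partners of two such ports reverses the sign. Both sides are again 0, since $\xi_c^2=0$. Otherwise there are $\prod_{c\text{ positive}} a_c!$ matchings, where $a_c$ counts the ports of colour c. They all have the same permutation sign, and λ computes it. ∎

Let Q be the sum of the $g_\tau$ over marked roots, and P the sum over the other marked tiles. By Lemma 6, $L(QP^N)$ is the number of solutions with tiles indexed 0,…,N and the root at index 0.

### The size bound

For positive c, substitute $z_c=x_c+iy_c$ and $z_{\bar c}=x_c-iy_c$. Let 𝕊 be the unit sphere in $\mathbb R^{2M}$. The integral of $z^a$ over 𝕊 vanishes unless $a_c=a_{\bar c}$ for all c. In that case it equals

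$$\frac{(M-1)!}{(M-1+n)!}\prod_{c\text{ positive}}a_c!,\qquad n=\sum_{c\text{ positive}}a_c .$$

For a product of tile monomials, n is the number of edges, which does not depend on the marking. So the coefficient of $t^N$ in

$$F(t)=\sum_N t^N\int_{\mathbb S}\lambda(QP^N)\,d\sigma$$

counts the same solutions as $L(QP^N)$, each with a positive weight.

Write P = P₀ + P₁, where P₀ is the part free of exterior variables. Every $g_\tau$ has even exterior degree, so $P_1^{M+1}=0$. For small t this gives

$$F(t)=\int_{\mathbb S}\ \sum_{j=0}^{M}\frac{t^j\,\lambda(QP_1^j)}{(1-tP_0)^{j+1}}\ d\sigma .$$

Theorem 5 applies with m = 2M and d = O(M). Hence, if a finite solution exists, there is one with $N\le N_0=M^{O(M)}$.

### The algorithm

We test whether $L(QP^N)\ne0$ for some N ≤ N₀. Only monomials of degree O(N₀) matter. On their span, truncated multiplication by P is an integer matrix of dimension $2^{\mathrm{poly}\|T\|}$, whose entries are computable in polynomial space.

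Iterated products of integers and of integer matrices are computable in space polylogarithmic in the input length [18]. We use this for the factorials and the matrix powers, recomputing input bits on demand. The total space is polynomial in ‖T‖. This proves the finite part of Theorem 3.

## 6. Arbitrary solutions

We show that every solution has a finite certificate, whose existence can be tested by Section 5.

### 6.1 Straightening the walks

Walks may make long excursions and return. We annotate these returns, as is customary for two-way automata, and add a second family of walks that never turn back.

A *label* assigns to each lane a value F(j) or B(j), with j ∈ [k]. An *annotated colour* is a triple (c,ℓ,ℓ′), where ℓ labels the inputs of a port and ℓ′ its outputs. Its dual is $(\bar c,\ell',\ell)$.

- An input or output (p,i) labelled F(j) is *forward*. Its *guide* is the input or output (p,j), respectively.
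- An input (p,i) labelled B(j) is *backward*, and its *return* is the output (p,j). Likewise, the return of an output labelled B(j) is the input (p,j). Returns must be forward.

An *annotated tile* is a tile of T with annotated colours and a second partial map γ from inputs to outputs. Walks along γ are *guide walks*.

The *local walk* from an input stays inside one tile. It applies δ, and whenever it reaches a backward output it continues from the return of that output. It ends when δ is undefined or it reaches a forward output.

An annotated tile is *admissible* if the following hold.

- **(A1)** γ never sends an input to an output of the same port, and it is injective on the inputs of each port.
- **(A2)** The local walk from a forward input s is finite. If it ends at an output o, then γ(guide(s)) = guide(o).
- **(A3)** The local walk from a backward input ends at its return.

**Lemma 7.** *Every connected solution can be annotated so that all its tiles are admissible and all guide walks halt.*

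*Proof.* Pass to the universal cover of the underlying multigraph. It is a tree-shaped closed assembly in which every walk halts. The *target* of an input is the tile where its walk halts.

Suppose the target of (p,i) lies on p's side of the edge at p. Label the input F(j), where j is the least lane of p with the same target. Otherwise the walk crosses this edge again. Label the input B(j), where j is the lane of the first such crossing. Outputs take the labels of the inputs they feed.

Consider an input that is a guide and whose target z is not its own tile. Let q be the port of that tile pointing towards z. The walk passes through a forward output of q. Let γ send the input to the guide of this output, which depends only on q and z. Leave γ undefined elsewhere.

Different guides at one port have different targets, which gives (A1). A local walk is the actual walk with its excursions away from the target deleted, which gives (A2) and (A3). Guide walks move towards their targets, so they halt. The construction is invariant under covering transformations and therefore descends to the solution. ∎

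A *returning tree* for an annotated colour c is a finite tree-shaped assembly with a distinguished open port p of colour c, such that the δ-walk from each backward input of p leaves at its return.

**Lemma 8.** *Let a closed assembly G of admissible tiles be the increasing union of finite assemblies Gₙ. Suppose that all guide walks in G halt. Suppose also that every open port of every Gₙ is matched in G to the distinguished port of a returning tree. Then all δ-walks in G halt.*

*Proof.* Call a backward output *honoured* if the walk from it reaches its return. Fix n. Backward outputs at open ports of Gₙ are honoured by assumption.

Let o be a backward output at a matched port of Gₙ, with return r. We use induction on the length of the longest guide walk in Gₙ ending at guide(r). This length is finite because Gₙ has no guide cycle.

The output o feeds a backward input. By (A3), the local walk from that input ends at the output feeding r. Let o′ be a backward output used by this local walk, with return r′. By (A2), the guide walk from guide(r′) passes next to guide(r). So o′ is honoured, by assumption or by induction. The actual walk therefore follows the local walk, and o is honoured.

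Thus all backward outputs in G are honoured. A walk from a backward input reaches a forward input. A walk from a forward input s either halts or reaches a forward input whose guide is the next input on the guide walk from guide(s). Since guide walks halt, all walks halt. ∎

### 6.2 Cables and traps

Fix a set I of admissible non-root tiles whose set of colours is closed under duality. These will be the tiles available in unlimited supply.

From now on, a *tree* is a finite nonempty tree-shaped assembly of tiles from I. A *chain* is a path-shaped tree with two distinct distinguished open ports: an *entry* on its first tile and an *exit* on its last. A guide walk *crosses* the chain if it enters at one of these ports and leaves at the other.

By (A1), guide walks never turn back. So attaching a tree at an open port creates no guide cycle. Also, distinct lanes that cross a chain in the same direction remain distinct.

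A *cable* is a pair (c,A), where c is a colour of I and ∅ ≠ A ⊆ [k]. It can *enter* a port of colour c and *leave* a port of colour $\bar c$.

A *step* from (c,A) to (c′,A′) is a tile of I with ports p and q of colours c and $\overline{c'}$, such that γ is defined on {p} × A and maps it onto {q} × A′. A sequence of steps forms a chain that *carries* its first cable to its last.

The *stuck* cables form the largest set with the following property: whenever a cable of the set enters any port of any tile of I, it makes a step to a cable of the set.

Form a directed graph on the stuck cables. It has an arc for each step, and an arc from (c,A) to (c,A′) whenever A ⊂ A′. A *trap* is a strongly connected component with no outgoing arc.

Steps preserve |A|, by (A1). Hence the cables of a trap are inclusion-maximal stuck cables, and any two of them are joined by a nonempty sequence of steps.

**Lemma 9.** *For every colour c of I and every lane i, there is a tree with an open port p of colour c in which the guide walk from (p,i) halts or leaves in a lane of a cable of some trap.*

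*Proof.* If no tree makes the walk halt, then (c,{i}) and all cables reachable from it by steps are stuck. Follow arcs to a trap, and take one more step. ∎

We need four notions for a trap S.

- A chain is *pure* for S if it carries a cable of S from entry to exit, and no other guide walk crosses it in either direction.
- S is *persistent* if, whenever a cable of S leaves a port of a tile of I, it results from a step through that tile from a cable of S.
- S is *merging* if some tile of I has two steps from cables of S that enter at different ports and leave at the same port as the same cable.
- A *receptor* for S in an assembly is an open port with an entering cable of S, all of whose guide walks halt in the assembly.

Call I *good* if the following hold.

- **(G1)** Every colour of I has a returning tree made of tiles from I.
- **(G2)** Every trap has a pure chain.
- **(G3)** Every non-persistent trap S is merging. Moreover, some returning tree made of tiles from I carries a cable of S from another open port to its distinguished port.

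A *seed* for I is a finite assembly of admissible tiles with exactly one root such that:

- **(S1)** it has no guide cycle;
- **(S2)** all guide walks from outputs of tiles outside I halt, so that these tiles have no open ports;
- **(S3)** the traps have receptors at pairwise distinct ports.

**Proposition 10.** *T has a solution if and only if some good I has a seed.*

Both directions use the next lemma. A *guard* for a receptor of S is a chain that contains a pure chain for S and carries a cable of S to the cable of the receptor. Guards exist by (G2) and strong connectivity. Attaching a guard moves the receptor to the entry of the guard.

**Lemma 11.** *Let I be good. Suppose a finite assembly of admissible tiles with one root satisfies (S1) and (S2). Suppose every trap has a receptor, and the receptors of the non-persistent traps are at distinct ports. Then attaching chains turns the assembly into a seed.*

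*Proof.* Suppose several chosen receptors share a port. Let S be the non-persistent trap among them, or any of them if all are persistent. Attach a guard for S.

Trace each of the other receptors backwards into the guard, using persistence, until it reaches an open port. This port is not the entry. Otherwise the traced cable would cross the pure chain, and so would be contained in a cable of S. By maximality it would equal that cable, contradicting the disjointness of distinct traps.

The number of pairs of traps sharing a port has decreased. Repeat. ∎

### 6.3 From a seed to a solution

Let I be good. We describe two ways to extend a seed to a larger seed.

**Operation 1: make a given guide walk halt.** Suppose the walk leaves the seed. If it leaves at the port of a chosen receptor, attach a guard there. The walk cannot cross the guard backwards. So it now halts, or leaves at a port without a chosen receptor.

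In the latter case, attach the tree of Lemma 9 at that port. If the walk still does not halt, it leaves at a new port q, in a cable of some trap S.

Join q to the receptor of S by a new chain that carries this cable to the cable of the receptor. Choose the chain to contain a pure chain. If S is non-persistent, let it also contain one of the two merging steps. This is possible by strong connectivity. The given walk now reaches the old receptor and halts.

Any new guide cycle would have to cross the new chain, and hence its pure part. It would then be carried to the old receptor and halt. So (S1) is preserved, and (S2) clearly is too.

It remains to replace the receptor of S. If S is non-persistent, the entry port of the unused merging step is a new receptor.

If S is persistent, trace the cable backwards from the old receptor. The trace never meets a tile outside I: by (S2), guide walks from such tiles halted without using this previously open port. The trace is finite, since the assembly is finite and has no guide cycle. So it ends at an open port, which is a receptor.

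Finally apply Lemma 11.

**Operation 2: attach returning trees.** For each non-persistent trap, first attach a chain at its receptor so that the new receptor has the cable delivered by the tree in (G3). Call the resulting assembly G′.

Attach the trees from (G3) at these receptors. Attach trees from (G1) at all other open ports of G′. Non-persistent traps retain receptors at distinct ports by (G3). Persistent traps retain receptors by backward tracing. Apply Lemma 11.

Now alternate the following forever: apply Operation 1 to each input present at the start of the round, and then apply Operation 2. The union is a closed assembly with one root in which all guide walks halt. Lemma 8 applies to the sequence of assemblies G′. Forgetting the annotations gives a solution of T.

### 6.4 From a solution to a seed

Take the connected component G of the root in a solution, and annotate it by Lemma 7. Let I be the set of annotated tiles that occur infinitely often. Its colours are closed under duality. Call the finitely many copies of tiles outside I *exceptional*.

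**Condition (G1).** The δ-walks starting at exceptional tiles visit only finitely many edges. For a colour c of I, choose a port p of colour c on a non-exceptional tile such that the edge at p is not among these edges.

The excursions from the backward inputs of p to their returns avoid exceptional tiles. Otherwise a walk from an exceptional tile would visit the edge at p. In the universal cover, the tile of p and the tiles on these excursions form a returning tree. This construction works for all but finitely many ports p.

**A ray for each trap.** Fix a trap S. An *occurrence* is a port of G together with an entering cable of S. There are infinitely many occurrences. Each occurrence on a non-exceptional tile has a unique successor, given by its step.

Guide walks halt in G, and stuck cables cannot halt in tiles of I. So repeated successors lead to an exceptional tile. The occurrences therefore form finitely many rooted, finitely branching trees. König's lemma gives a *ray* of distinct occurrences

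$$o_0\leftarrow o_1\leftarrow o_2\leftarrow\cdots$$

in which only o₀ is on an exceptional tile.

By (A1), two predecessors of one occurrence enter at different ports. So if S is not merging, each of these trees is a path, and only finitely many occurrences lack a predecessor. A failure of persistence at a tile of I would give infinitely many. Hence S is persistent or merging.

If S is merging, there are infinitely many branching occurrences. In that case choose the ray by always moving to a predecessor with infinitely many branching occurrences behind it. This ray passes through infinitely many merges.

**Condition (G3).** For large n, let p be the partner of the port of oₙ, and construct the returning tree at p as above. The lifted ray oₙ₊₁, oₙ₊₂, … moves away from p, so it passes out of this finite tree at another open port. This is the required tree.

**Condition (G2).** Among the chains carrying a cable of S, consider those crossed by the fewest lanes from entry to exit. Append any tile of I to such a chain, and take as the new exit the port where the cable of S leaves. By minimality, all crossing lanes go to this port.

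So the sets of crossing lanes at the exits of these minimal chains are stuck cables. Each contains a cable of S, and by maximality equals it. We thus have a chain crossed in the forward direction only by a cable of S.

Next take fresh copies of the tiles of oₙ,…,o₁, joined along the ray. Guide walks entering this chain at its exit copy k fixed guide walks of G, which halt. For large n, none of them crosses the chain.

Joining the two chains by steps in S gives a pure chain. Hence I is good.

**The seed.** Take a finite induced subassembly of G containing the exceptional tiles and all guide walks from them. It satisfies (S1) and (S2).

Follow each ray from o₀ until it first passes out of this subassembly. From there, follow it in the universal cover, and attach its next n tiles. Rays that pass out through the same port share their common initial tiles. We have attached only trees of tiles from I, so (S1) and (S2) still hold.

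The far end of each attached segment is a receptor for its trap. For a merging trap, every merge on the segment gives a further receptor, unless another ray branches off there. Each other ray branches off at most once.

So, for large n, each merging trap has receptors at more ports than there are traps. We can therefore choose distinct ports for the non-persistent traps. Lemma 11 gives a seed. This proves Proposition 10. ∎

### 6.5 The algorithm

The numbers of admissible tiles and of cables are polynomial in ‖T‖. We enumerate the sets I and compute their traps.

To test whether I is good, consider trees with at most two distinguished open ports. The *behaviour* of such a tree consists of the colours of these ports and the partial maps induced on them by δ-walks and by guide walks. There are polynomially many possible behaviours.

Removing the tile at one distinguished port splits a tree into smaller trees, each with at most two distinguished ports. So a least fixed-point iteration finds all realisable behaviours. Side branches do not affect guide walks between the distinguished ports, so this also covers chains. It decides (G1)–(G3).

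To test for a seed, build a tile system T′ from the admissible tiles, with γ as the transition map.

- Extend each colour by sets of *safe* inputs and outputs, which duality exchanges. Where γ is defined, it must send safe inputs to safe outputs. All outputs of tiles outside I must be safe.
- Add *caps*. These are one-port tiles with no safe input and an empty transition map.
- For each trap, add special caps whose safe outputs include a leaving cable of that trap. Use additional ports of fresh colours, on which walks halt, to join the root and the special caps in a row. This forces exactly one special cap per trap.

Deleting the caps from a finite solution of T′ gives a seed, because safe walks cannot enter a cap. Conversely, in a seed, declare safe exactly the inputs and outputs whose guide walks halt, and cap the open ports. This gives a finite solution of T′.

Since ‖T′‖ is polynomial in ‖T‖, Section 5 decides the existence of a seed in polynomial space. This completes the proofs of Theorems 3 and 1. ∎

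## 7. Applications

**ZOIQ.** Nominals become singleton predicates. Boolean combinations of roles and their inverses, role inclusions, Self concepts, number restrictions and assertions have their usual translations into C². An existential restriction over a regular role becomes a formula ⟨𝒜⟩(x), in which a test for a concept C is the transition x = y ∧ C(x). The translation is polynomial, which proves Corollary 2(1).

**SHACL.** Consider constraints

$$\varphi::=\top\mid s\mid v\mid\neg\varphi\mid\varphi\wedge\varphi\mid\exists\rho.\varphi\mid{\ge_n}\pi.\varphi\mid\mathrm{eq}(\pi,\pi')\mid\mathrm{disj}(\pi,\pi').$$

Here s is a shape name and v is a node. The path ρ is any regular expression over properties and their inverses. The paths π and π′ are unions of properties, inverse properties and the identity.

Represent shape names by unary predicates. Represent named nodes by disjoint predicates with at most one element each, and require listed target nodes to exist, as in the erratum of [1]. For each shape (s,φ,q), assert ∀x(s(x) ↔ φ(x)) and ∀x(q(x) → s(x)).

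The finite models of this C²_reg sentence correspond to nonempty graphs with faithful assignments. Containment of s in s′ fails exactly when the sentence has a finite model satisfying ∃x(s(x) ∧ ¬s′(x)). This proves Corollary 2(2), with counterexamples of at most doubly exponential size.

**Forests and successors.** A relation is a rooted forest if every element has at most one parent and reaches a parentless element by following parents. This is expressible in C²_reg. Requiring a single root and at most one child per element gives the successor relation of an order that is finite or of type ω. This proves Corollary 2(3).

**Counting cannot be extended to composite paths.** The language of [1] allows counting over concatenations, and the corresponding finite satisfiability problem is left open there. The standard grid argument (compare [10]) shows that it is undecidable.

Given a domino system, let one shape target the subjects of a property r. It requires each such node to have exactly one domino and one parity (i,j) ∈ (ℤ/2)², both encoded as classes. The node must have exactly two r-successors, both subjects of r. They must have parities (i+1,j) and (i,j+1) and matching dominoes. Finally, at most one r/r-successor may have parity (i+1,j+1).

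The two successor maps h and v then commute. On a finite graph, both are permutations of the eventual image of hv, which yields a periodic tiling. Conversely, a periodic tiling gives such a graph on a torus with even periods. So the shape fails to be contained in the empty shape exactly when a periodic tiling exists, and this is undecidable [19].
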